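# Smooth geodesic rays detect constant scalar curvature Kähler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, fibrewise positive solutions of the homogeneous complex Monge–Ampère equation near any normal crossing fibre of a Kähler degeneration. Hence every test configuration is approximated, together with its K-energy slope, by geodesic rays of smooth Kähler metrics. Combined with the recent solution of the uniform Yau–Tian–Donaldson conjecture, this proves the uniform version of Donaldson's geodesic stability conjecture for smooth rays. The result holds for all polarized manifolds, and for all Kähler classes when the automorphism group is discrete.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $V=\int_X\omega^n$ and $\mathcal H=\{u\in C^\infty(X):\omega_u>0\}$.

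A **smooth ray** is a function $u\in C^\infty(X\times[0,\infty))$, with $u_t\in\mathcal H$ for every $t$, that solves the geodesic equation. Equivalently [Se, D1], the function $U(x,\zeta)=u_{-\log|\zeta|^2}(x)$ satisfies $(\omega+dd^cU)^{n+1}=0$. We write $M$ for the K-energy and $M[u]=\lim_{t\to\infty}M(u_t)/t$ for its slope.

Donaldson [D1, Conjecture 12] proposed that smooth rays detect the non-existence of constant scalar curvature Kähler (cscK) metrics. With this motivation, Arezzo and Tian [AT] constructed smooth rays from degenerations with smooth central fibre. Their Question 1 asks for an extension to singular central fibres.

### Previous results

Few constructions of smooth rays are known. Besides [AT] and its reproof by Sun [Su], there are rays obtained from symmetry [D1, G] and the deformation result of Chen–Tang [CT]. Ross–Witt Nyström [RWN] found regular solutions near a smooth submanifold. The smooth weak geodesics of [DM] typically have degenerate metrics.

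A general test configuration defines a weak ray [PS]. This ray is $C^{1,1}$ [CTW] but need not be $C^2$ [SZ]. Geodesic segments also fail to be smooth [LV].

Geodesic stability has therefore been studied with weak rays. Chen–Cheng [CC] proved it for finite-energy rays. Darvas–Lu [DL] proved the uniform version for rays with bounded Laplacian, and judged improvements beyond $C^{1,1}$ "extremely unlikely". Following work of Li [Li], and alongside that of Boucksom–Jonsson [BJ] and Darvas–Zhang [DZ], Trusiani [T1, T2] showed that test configurations suffice. Their rays are again weak.

### Results

By a *test configuration* we mean the following data:

- a compact Kähler manifold $\mathcal X$ with a $\mathbb C^*$-equivariant modification $(q,\pi):\mathcal X\to X\times\mathbb P^1$, which is an isomorphism over $\mathbb P^1\setminus\{0\}$ and whose central fibre $\mathcal X_0$ has simple normal crossing support $D$;
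- a class $\mathcal A=q^*[\omega]+[\Delta]$, where $\Delta$ is a real divisor supported on $D$ and is a limit of such divisors for which the class is relatively Kähler.

Every normal ample test configuration and every Kähler test configuration takes this form after an equivariant resolution. So the singularities of the original central fibre are unrestricted.

Choose a smooth $S^1$-invariant form $\Omega\in\mathcal A$, write $\Omega=q^*\omega+[\Delta]+dd^c\Psi$, and put $u^{\mathcal X}_t=\Psi(\cdot,e^{-t/2})$. This path is well defined up to a bounded term. With $\bar S$ the mean scalar curvature, put
$$M^{\rm NA}(\mathcal X,\mathcal A)=\frac1V\Big((K_{\mathcal X/\mathbb P^1}+D-\mathcal X_0)\cdot\mathcal A^n+\frac{\bar S}{n+1}\mathcal A^{n+1}\Big).$$
This is at most the Donaldson–Futaki invariant, with equality when $\mathcal X_0$ is reduced. The class $[\omega]$ is *K-unstable* if $M^{\rm NA}<0$ for some test configuration.

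**Theorem A.** *For every test configuration and every $\varepsilon>0$ there is a smooth ray $u$ with*
$$\sup_X|u_t-u_t^{\mathcal X}|\le\varepsilon t+C_\varepsilon,\qquad |M[u]-M^{\rm NA}(\mathcal X,\mathcal A)|\le\varepsilon .$$

One cannot take $\varepsilon=0$ (Proposition 7.2).

Let $d_p$ be the Darvas metrics [Da], normalized so that $d_p(u,v)\le\sup|u-v|$. Let $E$ be the Monge–Ampère energy. The group $G=\mathrm{Aut}^0(X)$ acts on $\{E=0\}$. For paths $u,v$ put
$$\delta(u,v)=\limsup_{t\to\infty}\frac{d_1(u_t,v_t)}t,\qquad \|u\|_G=\limsup_{t\to\infty}\frac1t\inf_{g\in G}d_1\big(g\cdot0,\,u_t-E(u_t)\big).$$
If $G$ is trivial and $u$ is a smooth ray, then $\|u\|_G$ is the $L^1$ norm of $\dot u_0$ minus its mean. All $L^p$ norms use the relevant probability measure $V^{-1}\omega_\phi^n$.

**Theorem B.**

1. *Suppose that $[\omega]=c_1(L)$ for an ample line bundle $L$, or that $G$ is trivial. Then $[\omega]$ contains a cscK metric if and only if there is $c>0$ such that $M[u]\ge c\|u\|_G$ for every smooth ray $u$.*
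2. *Every K-unstable Kähler class contains a smooth ray along which $\frac d{dt}M(u_t)\le-c<0$ for all $t$.*
3. *If $[\omega]=c_1(L)$ is K-unstable, then*
$$\inf_{\phi\in\mathcal H}\|S(\omega_\phi)-\bar S\|_{L^2}=\sup_u\frac{-M[u]}{\|\dot u_0\|_{L^2}},$$
*where $u$ runs over the nonconstant smooth rays.*

In the polarized case, a finite-energy ray is *maximal* if it is a $\delta$-limit of rays of ample test configurations. Up to parallelism, maximal rays form the space $\mathcal E^{1,\rm NA}$ of finite-energy non-Archimedean potentials [BBJ, BJ].

**Theorem C.** *Let $[\omega]=c_1(L)$. Every smooth ray is maximal. Conversely, for every maximal ray $v$ there are smooth rays $u^j$ with $\delta(u^j,v)\to0$ and $M[u^j]\to M[v]$. Thus $\mathcal E^{1,\rm NA}$ is the completion of the space of smooth rays.*

These results rest on an existence theorem that needs no group action. Let $dV_{\log}$ denote the volume form of a Hermitian metric on the logarithmic tangent bundle $T_Z(-\log D)$.

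**Theorem D.** *Let $(Z,\Omega)$ be a compact connected Kähler manifold of dimension $N=n+1$, with a holomorphic map $\pi$ onto a curve. Suppose that the fibre over a point $0$ has simple normal crossing support $D$. Using a local coordinate at $0$, put $t=-\log|\pi|^2$. For every $\varepsilon>0$ there are a neighbourhood $U$ of $D$, a constant $C$ and a function $\Phi\in C^\infty(U\setminus D)$ such that $\tilde\Omega=\Omega+dd^c\Phi$ satisfies:*

*(a) $\tilde\Omega\ge0$, $\tilde\Omega^{N}=0$, and $\tilde\Omega$ is strictly positive on the fibres of $\pi$;*

*(b) $|\Phi|\le\varepsilon t+C$;*

*(c) $C^{-1}t^{-2n}\,dV_{\log}\le\tilde\Omega^n\wedge i\,d\log\pi\wedge d\log\bar\pi\le C\,dV_{\log}$.*

*If $S^1$ acts holomorphically on $Z$, preserving $\Omega$ and $D$, then $\Phi$ can be taken invariant.*

Theorems A, D and B(2) are independent of the recent work on the Yau–Tian–Donaldson conjecture. The other statements combine Theorem A with results quoted in Section 7.

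Two parts of Donaldson's original formulation are not decided here. We do not prescribe the starting point of the ray. And in a K-semistable class without a cscK metric, B(1) gives rays of arbitrarily small normalized slope, but not necessarily one of slope zero.

### Method

Write the fibre as $\sum m_jD_j$. We construct a Kähler metric with commuting circle actions near the $D_j$, whose orbits bound holomorphic discs in a twisted logarithmic cotangent bundle. We then flow a convex hypersurface around $D$ in imaginary time. This sweeps out the Monge–Ampère foliation.

The description of solutions by discs is due to Semmes and Donaldson [Se, D2]. For one smooth divisor, such a circle action comes from [RWN]. Commuting circle actions near normal crossing divisors are known in symplectic topology [TMZ]. The new point is to obtain both properties at once.

In Sections 2–5 we work in the setting of Theorem D. "Invariant" refers to the given, possibly trivial, circle action.

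## 2. Almost flat charts

Our objects depend on an integer $\nu\to\infty$, and all assertions are for large $\nu$. A tensor written in charts is $o(1)$ if each of its $C^m$ norms tends to zero, uniformly over the charts. It is $O(1)$ if each of these norms is bounded. Distances are normalized so that $dd^c|z|^2$ is Euclidean.

A *model* is a pair $(k,K)$, where $0\le k\le N$ and $K$ is one of the following groups acting on $\mathbb C^N$:

- a closed group of diagonal unitary matrices;
- when $k<N$, the product of a finite diagonal group acting on $z_1,\dots,z_{N-1}$ with the imaginary translations of $z_N$.

A *chart* with this model is a holomorphic covering map from a convex $K$-invariant open subset of $\mathbb C^N$ onto an invariant open subset of $Z$. We require that the $K$-orbits be the preimages of the $S^1$-orbits. We also require that the components of $D$ meeting the image be, after renumbering, $D_j=\{z_j=0\}$ for $j\le k$.

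**Lemma 2.1.** *There are numbers $\lambda_\nu\to\infty$, invariant Kähler forms $\Omega_\nu\in\lambda_\nu[\Omega]$, and finite covers of $Z$ by invariant open sets $W$, with the following properties.*

1. *The cover is a union of $2N+1$ families of pairwise disjoint sets. Every ball of radius $\nu$ lies in some $W$. Some point has distance more than $\nu$ from $D$.*
2. *The $\nu$-neighbourhood of each $W$ lies in a chart that is injective on balls of radius $\nu$. The models belong to a finite set independent of $\nu$. The second derivatives of the coordinate changes are $o(1)$.*
3. *In each chart, $\Omega_\nu=dd^c(|z|^2+f)$, where $f$ is $K$-invariant and $\nabla^2f=o(1)$. If $k\ge1$, then $d\log\pi=\sum_{j\le k}m_j\,dz_j/z_j+o(1)$.*

*Proof.* We first make the components of $D$ almost orthogonal. Let $s_j$ define $D_j$. Choose a Hermitian metric with $|s_j|$ invariant, and let $\Theta_j$ be its curvature. Then
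$$\Omega^\alpha:=\Omega+\eta\sum_jdd^c\log(|s_j|^2+\alpha^2)=B+\sum_jc_j\,\tfrac i{2\pi}\nabla s_j\wedge\overline{\nabla s_j},$$
where
$$B=\Omega-\eta\sum_j\frac{|s_j|^2}{|s_j|^2+\alpha^2}\Theta_j,\qquad c_j=\frac{\eta\alpha^2}{(|s_j|^2+\alpha^2)^2}.$$
Fix $\eta>0$ so that $\Omega/2\le B\le2\Omega$ for all $\alpha>0$.

We claim that, as $\alpha\to0$, the normalized $\Omega^\alpha$-inner product of $\nabla s_j$ and $\nabla s_l$ tends to zero uniformly on $D_j\cap D_l$, for $j\ne l$. Work near a point $x$ of this intersection. Complete the forms $\nabla s_a$ with $x\in D_a$ to a coframe; the remaining coefficients $c_a$ tend to zero near $x$. Now multiply each of these forms $\nabla s_a$ by $(1+c_a)^{1/2}$. In the new coframe the matrix of $\Omega^\alpha$ is bounded above and below. On $D_j\cap D_l$ we have $c_j=c_l\to\infty$, so the off-diagonal entries in rows $j$ and $l$ tend to zero. The same then holds for the inverse matrix, which proves the claim.

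Given $\nu$, fix $\alpha$ so that these inner products are less than $1/\nu$.

At a fixed point of $S^1$, linearize the action. At any other point, take a flow box for the generating holomorphic vector field, and linearize the finite stabilizer on a transversal. In both cases, defining functions of the $D_j$ that transform by characters can be included among the coordinates. By the slice theorem, this gives a chart around each orbit. Only finitely many slice representations occur, so there are finitely many models.

After a $K$-equivariant linear change of coordinates preserving the $D_j$, the matrix of $\Omega^\alpha$ at the origin is within $O(1/\nu)$ of the identity. The form has a $K$-invariant potential. Indeed, in the translation case the derivative of any potential in $\operatorname{Im}z_N$ is pluriharmonic, and we subtract a pluriharmonic primitive. We then average over the compact factor of $K$.

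Subtract the invariant pluriharmonic quadratic terms. In the translation case also subtract $\operatorname{Re}z_N^2=2(\operatorname{Re}z_N)^2-|z_N|^2$. The potential becomes $|z|^2+f$ with $f$ invariant. After shrinking the chart, $|\nabla^2f|=O(1/\nu)$.

The compact metric space $Z/S^1$ has dimension at most $2N$. Hence our cover has a finite refinement consisting of $2N+1$ families of disjoint invariant open sets, each with closure inside a chart.

Finally replace $\Omega^\alpha$ by $\lambda\Omega^\alpha$ and $z$ by $\lambda^{1/2}z$. This leaves $\sup|\nabla^2f|$ unchanged. It multiplies distances by $\lambda^{1/2}$, and multiplies all the other errors in (2) and (3) by negative powers of $\lambda$. Take $\lambda=\lambda_\nu$ large enough. ∎

## 3. A Nash–Moser lemma

Fix a model and a radius $\rho>0$. Let $w$ be the coordinate on $\mathbb C^N$. For $j\le k$, let $R_j$ generate the rotation of $w_j$. These rotations commute with $K$. Functions and forms have Fourier expansions with respect to each $R_j$; for instance, $w_j$ and $dw_j$ have frequency $1$.

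A complex function or form is **admissible** if it is $K$-invariant and, for each $j\le k$, has only $R_j$-frequencies $\ge0$ on $\{|w_j|\le\rho\}$.

A pair $v=(v',v'')$ of $\mathbb C^N$-valued functions or forms is **admissible** if it transforms under $K$ like $(dw,d\bar w)$ and, on $\{|w_j|\le\rho\}$,
$$v'_a\text{ has only $R_j$-frequencies }\ge\delta_{aj},\qquad v''_a\text{ has only $R_j$-frequencies }\ge-\delta_{aj}.\tag{3.1}$$

For a pair $\Lambda$ of 1-forms and a pair $v$ of functions, put
$$\beta(\Lambda,v)=v''\cdot\Lambda'-v'\cdot\Lambda''+v''\cdot dv'.$$
This form is admissible when $\Lambda$ and $v$ are. For a pair of functions $P=(z,p)$, direct expansion gives
$$(p+v'')\cdot d(z+v')=p\cdot dz+\beta(dP,v)+d(p\cdot v'),\tag{3.2}$$
$$\beta(dP,v_0+v_1)=\beta(dP,v_0)+\beta(dP+dv_0,v_1)+d(v_0''\cdot v_1').\tag{3.3}$$

**Lemma 3.1.** *On $\mathbb C^N$, let $\Lambda=(dw,d\bar w)+o(1)$ be an admissible pair of 1-forms, $e=o(1)$ an admissible 1-form, and $\chi=O(1)$ an admissible function. Then there are an admissible pair $v=o(1)$ and an admissible function $S=o(1)$, both vanishing where $\chi$ does, such that*
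$$\beta(\Lambda,v)+dS=\chi e.$$

*Proof.* We use the Nash–Moser theorem in the following form [Ha, III.1.1.3]. A smooth tame map between open subsets of tame Fréchet spaces is open if its derivative has a smooth tame family of right inverses.

The space $C_b^\infty(\mathbb C^N)$ of functions with all derivatives bounded is tame. Indeed, the Littlewood–Paley decomposition exhibits it as a tame direct summand of the space of exponentially decreasing sequences in $C_b^0$.

The admissible subspaces are tame direct summands, as one sees coefficient by coefficient. For each $j$, take the part with forbidden frequencies on $\{|w_j|\le\rho\}$, extend it by Seeley's extension operator in the variable $|w_j|$, and subtract it. This is a projection that loses at most two derivatives. These projections commute with one another and with $K$. To impose equivariance, average over the compact factor of $K$. In the translation case, also restrict to $\operatorname{Im}w_N=0$ and extend by translation.

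On these tame spaces consider the polynomial differential operator
$$\mathcal P(\Lambda,\chi,u,s)=\big(\Lambda,\ \chi,\ u''\cdot\Lambda'-u'\cdot\Lambda''+u''\cdot d(\chi u')+\chi\,ds+2s\,d\chi\big),$$
where $u$ is a pair and $s$ is a function. As in Nash's treatment of isometric embeddings, we make the linearized equation algebraic by a side condition. If $\dot s=-u''\cdot\dot u'$, the derivative of the last component in the direction $(\dot u,\dot s)$ is
$$L\dot u=\dot u''\cdot\big(\Lambda'+d(\chi u')\big)-\dot u'\cdot\big(\Lambda''+d(\chi u'')\big).$$

At the base point $((dw,d\bar w),0,0,0)$ this is $L_0\dot u=\dot u''\cdot dw-\dot u'\cdot d\bar w$. By (3.1), $L_0$ is an isomorphism from admissible pairs to admissible 1-forms. Near the base point, $L$ is a pointwise invertible matrix. Its inverse preserves admissibility by the Neumann series, and is smooth tame in all variables. Variations of $\Lambda$ and $\chi$ are moved to the right-hand side of the linearized equation. So $D\mathcal P$ has a smooth tame family of right inverses, and $\mathcal P$ is open near the base point.

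Choose $c_\nu\to0$ so slowly that $e/c_\nu=o(1)$. By openness, there are $u,s=o(1)$ with
$$\mathcal P(\Lambda,c_\nu\chi,u,s)=(\Lambda,c_\nu\chi,e/c_\nu).$$
Multiply the last component by $c_\nu\chi$, and take $v=c_\nu\chi u$ and $S=c_\nu^2\chi^2s$. ∎

## 4. Commuting circle actions whose orbits bound discs

Let $T_j(r)$ be the open $r$-neighbourhood of $D_j$ for $\Omega_\nu$.

An **adapted structure of width $r$** on an invariant open set $O\subset Z$ consists of an invariant real function $\psi=o(1)$ on all of $Z$, and invariant vector fields $\xi_j$ on $O\cap T_j(r)$, with the following properties.

**(A1)** The $\xi_j$ commute. Every trajectory defined for time $2\pi$ is $2\pi$-periodic. In the charts, $\xi_j$ differs by $o(1)$ from the rotation field of $z_j$.

**(A2)** In the chart of $W$, put $\varphi=|z|^2+f+\psi$ and $p_a=\partial\varphi/\partial z_a$. Along each closed trajectory of $\xi_j$ meeting $W$, the function $z_a$ has only frequencies $\ge\delta_{aj}$, and $p_a$ has only frequencies $\ge-\delta_{aj}$.

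These conditions can be checked in any one chart at a given point. For (A1) this follows from Lemma 2.1. If (A2) holds, the trajectory bounds a holomorphic disc lying in its convex hull, with centre on $D_j$. So holomorphic functions have frequencies $\ge0$ along it, and those vanishing on $D_j$ have frequencies $\ge1$. A change of coordinates and potential gives
$$\tilde p_a=\sum_b\frac{\partial z_b}{\partial\tilde z_a}\,p_b+(\text{a holomorphic function}).$$
Since $\partial z_j/\partial\tilde z_a$ vanishes on $D_j$ for $a\ne j$, (A2) is preserved.

**Proposition 4.1.** *There is an adapted structure of width $10$ on all of $Z$.*

Write $O^L$ for the set of points whose closed $L$-ball lies in $O$. Start with $O=\emptyset$, $\psi=0$ and $r=10+6(2N+1)$. The proposition follows by applying the next lemma once to each family in Lemma 2.1. The members of the cover still cover $Z$ after collars of bounded width are removed.

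**Lemma 4.2.** *Let $r\ge16$, and let $\mathcal W$ be the union of one of the families. If there is an adapted structure of width $r$ on $O$, then there is one of width $r-6$ on $O^L\cup\mathcal W^L$, where $L$ depends only on $N$ and $r$.*

*Proof.* The members $W$ of the family are disjoint, so we treat them separately. The estimates are uniform because there are finitely many models.

Apart from the use of Lemma 3.1, each operation below uses only data within a distance bounded in terms of $N$ and $r$. The phrases "on $O$" and "on $W$" allow the removal of a collar of such bounded width. We obtain $K$-invariant $O(1)$ cutoffs by mollifying indicator functions with a radial kernel.

*Step 1: linearize the existing actions.* Start with $w=z$ on $O\cap W$. For $j=1,\dots,k$ in turn, form the average
$$\tilde w(x)=\frac1{2\pi}\int_0^{2\pi}e^{-\theta R_j}\,w\big(e^{\theta\xi_j}x\big)\,d\theta$$
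and replace $w$ by $w+\kappa_0(|w_j|)(\tilde w-w)$. Here $\kappa_0=1$ on $[0,r-2]$ and $\kappa_0=0$ on $[r-1,\infty)$.

This step makes $w$ equivariant for $\xi_j$. Because the fields commute, it preserves the equivariance already obtained, up to an $o(1)$ loss of width. At the end, cut off $w-z$ near the boundary of $O\cap W$. We obtain smooth $K$-equivariant coordinates $w=z+o(1)$ on $W$ such that
$$\xi_j=R_j\quad\text{on }O\cap\{|w_j|\le r-3\}.$$

From now on we work in the coordinates $w$, with $\rho=r-5$. Put $\kappa_j=\kappa(|w_j|)$, where $\kappa=1$ near $[0,\rho]$ and $\kappa=0$ on $[r-4,\infty)$.

*Step 2: remove the forbidden frequencies.* Let $P=(z,p)$. The pair $P-(w,\bar w)$ is $K$-equivariant. Its first component is $o(1)$, and its differential is $o(1)$.

For each $j$ in turn, subtract $\kappa_j$ times the part that violates (3.1). Each correction is $o(1)$: in the second component only nonzero frequencies are removed, and these are controlled by the differential. We obtain $P_0=(z_0,p_0)=P+v_0$, with $P_0-(w,\bar w)$ admissible and $v_0=o(1)$. By (A2), $v_0=0$ on $O$.

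The image of $P_0$ need not be the graph of $\partial\varphi_0$ for a real function $\varphi_0$. For that we need $\operatorname{Re}(p_0\cdot dz_0)$ to be exact.

*Step 3: find an admissible correction.* For a form $\gamma$ with $R_j$-Fourier components $\gamma_m$, put
$$h_j\gamma=\sum_{m\ne0}\frac1{im}\,\iota_{R_j}\gamma_m .$$
This is a real operator, and $(dh_j+h_jd)\gamma=\gamma-\gamma_0$. Define
$$A_j=1-d\,\kappa_jh_j-\kappa_jh_j\,d,\qquad A=A_1\cdots A_k,\qquad h=\sum_j\kappa_jh_jA_{j+1}\cdots A_k .$$
Then $1-A=dh+hd$.

Both $A$ and $h$ are real and continuous on $C_b^\infty$. They commute with $K$ and with the rotations, and they preserve admissibility. Moreover $A\gamma$ is $R_j$-invariant on $\{|w_j|\le\rho\}$. So $A\gamma$ is admissible whenever $\gamma$ is $K$-invariant. In particular, $A$ turns $K$-invariant cutoffs into admissible ones.

Put $\sigma=p\cdot dz=\partial\varphi$, so that $d\sigma$ is purely imaginary. Set
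$$\beta_0=\beta(dP,v_0),\qquad B=d(p_0\cdot dz_0)=d\sigma+d\beta_0,\qquad e=-hB-A\beta_0 .$$
The form $B$ is admissible, so $e$ is admissible. We have $\beta_0=o(1)$ and $B=\sum d\bar w_a\wedge dw_a+o(1)$. Since $h$ kills this standard form, $e=o(1)$.

On $O$ we have $\beta_0=0$ and $B=d\sigma$. On $O\cap\{|w_j|\le r-3\}$ this purely imaginary form has no negative $R_j$-frequencies, so it is $R_j$-invariant. Hence $e=0$ on $O$. Finally, $h\,d\sigma$ is imaginary, so
$$\operatorname{Re}(\beta_0+e)=\operatorname{Re}(\beta_0-A\beta_0-h\,d\beta_0)=d\operatorname{Re}(h\beta_0).\tag{4.1}$$

*Step 4: solve, and recover the potential.* Use an admissible cutoff to extend $dP_0-(dw,d\bar w)$ and $e$ from $W$ to $\mathbb C^N$. Choose an admissible cutoff $\chi$ that equals $1$ on the support of $e$ and vanishes on a further shrinking of $O$. Lemma 3.1 gives admissible $v_1,S=o(1)$, vanishing on $O$, with $\beta(dP_0,v_1)+dS=e$ on $W$.

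Put $v=v_0+v_1$. By (3.3) and (4.1),
$$\operatorname{Re}\beta(dP,v)=dS_1,\qquad S_1=\operatorname{Re}(h\beta_0-S+v_0''\cdot v_1').$$
The function $S_1$ is $K$-invariant, is $o(1)$, and vanishes on $O$. The map $w\mapsto z+v'$ is an embedding close to the identity. Define $\varphi_1$ by
$$\varphi_1(z+v')=\varphi(z)+2\operatorname{Re}(p\cdot v')+2S_1 .$$
By (3.2), $(\partial\varphi_1/\partial z)(z+v')=p+v''$.

The difference $(\varphi_1-\varphi)(z+v')$ equals $2S_1$ minus the remainder in the first-order Taylor expansion of $\varphi$ at $z$. Since $\nabla^2\varphi$ is $O(1)$ and $K$-invariant, this difference is $o(1)$ and $K$-invariant. It vanishes on $O$.

Cut off $\varphi_1-\varphi$ near the boundary of $W$ and add the result to $\psi$. On $W$, let the new $\xi_j$ be the push-forward of $R_j$ under $w\mapsto z+v'$. Then (A1) holds, and (A2) holds because $P+v$ satisfies (3.1). On $O\cap W$ the new data agree with the old, so they patch. ∎

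## 5. Proof of Theorem D

Take the structure of Proposition 4.1. Put $\Omega'=\Omega_\nu+dd^c\psi$, so that $\Omega'=-\frac i{2\pi}d\sigma$ with $\sigma=\partial\varphi$. In this section $c,C>0$ denote constants independent of $\nu$. When working within bounded distance of a point, we subtract an affine function from $\varphi$ so that $p=O(1)$ there.

### The hypersurface

By (A2), the imaginary form $d\sigma=\sum dp_a\wedge dz_a$ has no negative frequencies. It is therefore $\xi_j$-invariant on $T_j(9)$. Let
$$\mu_j(x)=\frac1{2\pi i}\oint\sigma,$$
where the integral is over the $\xi_j$-trajectory through $x$. This function is real and independent of the local potential. We have
$$\mu_j=|z_j|^2+o(1),\qquad \iota_{\xi_j}d\sigma=-i\,d\mu_j,\qquad \xi_l\mu_j=0.\tag{5.1}$$
The first identity follows from (A1). The second is Cartan's formula applied to the average of $\sigma$. For the third, $\xi_l\mu_j=i\,d\sigma(\xi_j,\xi_l)$ is constant along each $\xi_l$-orbit and has mean zero on it.

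Fix a smooth convex function $g:\mathbb R\to[0,\infty)$ that vanishes exactly on $[4,\infty)$ and has $g(1)=1$. Put
$$Q=\sum_jg(\mu_j),\qquad b_j=-g'(\mu_j)\ge0,\qquad \Gamma=\{Q=1\},\qquad U=\{Q\ge1\},$$
where $g(\mu_j)$ and $b_j$ are extended by zero. On $\Gamma$ we have $\mu_j\ge1$ and $c\le\sum b_j\le C$. So $dQ=-\sum b_j\,d\mu_j$ does not vanish there. Thus $U$ is a neighbourhood of $D$ with smooth compact boundary $\Gamma$.

### Flowing in imaginary time

Given $x_0\in\Gamma$, let $I$ be the set of $j$ with $\operatorname{dist}(x_0,D_j)\le3$. The fields $\xi_j$, $j\in I$, generate a torus action near the orbit of $x_0$. There $\frac12\le|z_j|\le4$ for $j\in I$, and $b_j=0$ for $j\notin I$.

Expand $z$ and $p$ in Fourier series along the torus orbits. Replace $e^{im\cdot\theta}$ by $e^{-m\cdot\tau}$, where $\tau\in\mathbb C^I$ and $\operatorname{Re}\tau_j\ge0$. By (A2), this defines smooth functions $z(x,\tau)$ and $p(x,\tau)$. Up to the monomial factors prescribed by (A2), they are holomorphic functions of $(e^{-\tau_j})$ on the unit polydisc. The maximum principle and (A1) give
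$$\begin{aligned}\log z_j(x,\tau)&=\log z_j(x)-\tau_j+o(1)&&(j\in I),\\ z_a(x,\tau)&=z_a(x)+o(1)&&(a\notin I).\end{aligned}\tag{5.2}$$
These estimates are uniform in $\tau$ and include all derivatives. In the same way, $z_jp_j$ for $j\in I$ and $p_a$ for $a\notin I$ are $O(1)$.

On $(x,\tau)$-space we have
$$d\big(p(x,\tau)\cdot dz(x,\tau)\big)=d\sigma+\sum_{j\in I}d\tau_j\wedge d\mu_j,\tag{5.3}$$
with $d\sigma$ and $\mu_j$ evaluated at $x$. Indeed, for $\tau=-i\theta$ the left side is the pull-back of $d\sigma$ by the action map, and the identity follows from (5.1). The coefficients on both sides are holomorphic on the polydisc up to monomial factors. They are therefore determined by their values on the torus.

Define
$$F:\Gamma\times[0,\infty)\to Z\setminus D,\qquad F(x,s)=z\big(x,s\,b(x)\big).$$
By uniqueness of holomorphic extension, $F$ is independent of the chart and of $I$. For the same reason, the 1-form
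$$\gamma=(p\cdot dz)\big|_{\tau=sb(x)}-F^*\partial\varphi$$
is independent of these choices and of the local potential. So it is globally defined on $\Gamma\times[0,\infty)$. By (5.2) and Lemma 2.1(3),
$$\partial_s\log(\pi\circ F)=-\sum m_jb_j+o(1),\qquad\text{hence}\qquad c\le\partial_s(t\circ F)\le C.\tag{5.4}$$
In (5.4) and for the rest of this section, only uniform smallness of the errors is used.

**Lemma 5.1.** *The map $F$ is a diffeomorphism onto $U\setminus D$.*

*Proof.* For $(y,\dot s)\in T_x\Gamma\oplus\mathbb R$, put
$$\eta_j=-d(sb_j)(y,\dot s)=s\,g''(\mu_j)\,d\mu_j(y)-b_j\dot s .$$
Since $\sum b_j\,d\mu_j(y)=0$ and $g$ is convex,
$$\sum_j\eta_j\,d\mu_j(y)=s\sum_jg''(\mu_j)\,d\mu_j(y)^2\ge0.\tag{5.5}$$

On the target use the logarithmic norm
$$|\cdot|_{\log}^2=\sum_{j\in I}|dz_j/z_j|^2+\sum_{a\notin I}|dz_a|^2.$$
By (5.2), the components of $dF(y,\dot s)$ in this coframe are $y_j/z_j(x)+\eta_j$ and $y_a$, up to an error $o(1)(|y|+|\eta|)$. Also
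$$\sum_{j\in I}|y_j+z_j\eta_j|^2+\sum_{a\notin I}|y_a|^2=|y|^2+\sum_j|z_j|^2\eta_j^2+\sum_j\eta_j\,d|z_j|^2(y).$$
By (5.1) and (5.5), the last sum is at least $-o(1)|y||\eta|$. Therefore, uniformly in $s$,
$$c(|y|+|\eta|)\le|dF(y,\dot s)|_{\log}\le C(|y|+|\eta|).\tag{5.6}$$
If $y=0$ and $\eta=0$, then $\dot s=0$. So $F$ is a local diffeomorphism. It is proper by (5.4).

At $s=0$ the map $F$ is the inclusion of $\Gamma$, and $dQ(\partial_sF)=2\sum b_j^2|z_j|^2+o(1)>0$. Glue $F$ along $\Gamma$ to the inclusion of $\{Q\le1\}$. The result is a proper local homeomorphism to the connected manifold $Z\setminus D$, hence a covering. The image of $F$ stays within bounded distance of $D$. By Lemma 2.1(1), some point therefore has exactly one preimage. So the covering has degree one. ∎

### The solution

Restrict (5.3) to $x\in\Gamma$ and $\tau=sb(x)$. Its last term becomes $d\big(s\sum b_j\,d\mu_j\big)$, which vanishes because $Q$ is constant on $\Gamma$. Thus
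$$d\gamma=\mathrm{pr}^*(d\sigma|_\Gamma)-F^*d\sigma,$$
where $\mathrm{pr}$ is the projection to $\Gamma$.

This form is purely imaginary, so $\gamma+\bar\gamma$ is closed. It vanishes at $s=0$. Hence $\gamma+\bar\gamma=d\Phi_0$ for a unique function $\Phi_0$ vanishing at $s=0$.

Use $F$ to identify $\Gamma\times[0,\infty)$ with $U\setminus D$. Then $\gamma$ has type $(1,0)$, so $\gamma=\partial\Phi_0$. We conclude that
$$\Omega_0:=\Omega'+dd^c\Phi_0=\mathrm{pr}^*(\Omega'|_\Gamma).$$

A symplectic form restricted to a hypersurface has real rank $2N-2$. So $\Omega_0$ is a real $(1,1)$-form of constant complex rank $n$. At $s=0$ it is positive on the complex tangent space of $\Gamma$. By continuity in $s$, it is semipositive everywhere. Its kernel is the complex line containing $\partial_sF$, and this line is transverse to the fibres of $\pi$ by (5.4). This proves (a) for $\Omega_0$.

By (5.2) and the bounds on $z_jp_j$ and $p_a$, we have $|\partial_s\Phi_0|\le C$. With (5.4), this gives
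$$|\Phi_0|\le Ct+C_\nu .\tag{5.7}$$

For fixed $\nu$, the norm $|\cdot|_{\log}$ is uniformly equivalent to a Hermitian metric on $T_Z(-\log D)$. The lower bound in (5.6) shows that the eigenvalues of $\Omega_0$ in this norm are at most $C$. The upper bound gives $\|dF\|\le C(1+s)$, so the $n$ nonzero eigenvalues are at least $c(1+s)^{-2}$. By (5.4), $|d\log\pi|$ is bounded above and below on unit vectors in the kernel. These facts give (c) for $\Omega_0$, after shrinking $U$.

Finally, write $\Omega'=\lambda_\nu\Omega+dd^c\phi_\nu$ with $\phi_\nu$ smooth and invariant, and put $\Phi=\lambda_\nu^{-1}(\Phi_0+\phi_\nu)$. The constant $C$ in (5.7) is independent of $\nu$, so (b) holds once $\nu$ is large. Every construction above is invariant. ∎

## 6. Proof of Theorem A

A change of size $\eta$ in $\Delta$ changes $u^{\mathcal X}_t$ by $O(\eta)t+O(1)$ and changes $M^{\rm NA}$ by $O(\eta)$. Adding $c\mathcal X_0$ to $\Delta$ adds $ct+O(1)$ to $u_t^{\mathcal X}$ and leaves $M^{\rm NA}$ unchanged. Adding $ct$ to a smooth ray gives a smooth ray with the same slope. So we may assume that $\Omega$ is Kähler.

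Write $v_t=u_t^{\mathcal X}\in\mathcal H$. The slope formula of [BHJ], extended to Kähler classes in [SD], states that $M[v]=M^{\rm NA}(\mathcal X,\mathcal A)$.

Apply Theorem D to $Z=\mathcal X$ with its circle action. For $t\ge T$ large, put $u_t=(\Psi+\Phi)(\cdot,e^{-t/2})$. By (a) and invariance, this is a smooth geodesic in $\mathcal H$. By (b),
$$\sup_X|u_t-v_t|\le\varepsilon t+C.$$

It remains to compare slopes. The Chen–Tian formula writes $M(\phi)$ as the entropy
$$\mathrm{Ent}(\phi)=\frac1V\int_X\log\frac{\omega_\phi^n}{\omega^n}\,\omega_\phi^n$$
plus a functional with differential $V^{-1}\big(\bar S\omega_\phi^n-n\,\mathrm{Ric}(\omega)\wedge\omega_\phi^{n-1}\big)$. This measure has bounded total variation. So the second functional is Lipschitz on $\mathcal H$ for the sup norm.

Near $D$, define $\ell$ by
$$dV_{\log}=e^{\ell}\,q^*\omega^n\wedge i\,d\log\pi\wedge d\log\bar\pi .$$
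Locally, $\ell$ is a smooth function plus a linear combination of the $\log|z_j|^2$. Hence $\pm dd^c\ell\le C_0\Omega$ away from $D$, with $C_0$ independent of $\varepsilon$. Let $\ell_t$ be the restriction of $\ell$ to the fibre over $e^{-t/2}$. By (c), and because $\Omega$ and $d\log\pi$ are bounded in the logarithmic metric,
$$C^{-1}t^{-2n}e^{\ell_t}\omega^n\le\omega_{u_t}^n\le Ce^{\ell_t}\omega^n,\qquad \omega_{v_t}^n\le Ce^{\ell_t}\omega^n .$$
In particular $\int_Xe^{\ell_t}\omega^n\le CVt^{2n}$. These bounds and Jensen's inequality give
$$\mathrm{Ent}(\phi)=\frac1V\int_X\ell_t\,\omega_\phi^n+O(\log t)\qquad\text{for }\phi=u_t\text{ and }\phi=v_t .$$
Integrating by parts, and using $\pm dd^c\ell_t\le C_0\omega_{v_t}$, we get
$$\Big|\int_X\ell_t(\omega_{u_t}^n-\omega_{v_t}^n)\Big|=\Big|\sum_{j=0}^{n-1}\int_X(u_t-v_t)\,dd^c\ell_t\wedge\omega_{u_t}^j\wedge\omega_{v_t}^{n-1-j}\Big|\le nC_0V\sup_X|u_t-v_t| .$$
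Thus $|M[u]-M[v]|\le C_1\varepsilon$, with $C_1$ independent of $\varepsilon$.

Translate time by $T$ so that the ray starts at $0$. This changes it by a bounded amount, since $\sup|\dot u_t|$ is constant along a smooth geodesic. Replacing $\varepsilon$ by $\varepsilon/(1+C_1)$ finishes the proof. ∎

## 7. Consequences

We use the following known results.

**(K1)** If a cscK metric exists, then $M(\phi)\ge c\inf_{g\in G}d_1(g\cdot0,\phi)-C$ on $\{E=0\}$, for some $c>0$ [BDL]. Conversely, a cscK metric exists if $M[v]\ge c\|v\|_G$ for all finite-energy rays [CC; DL, Theorem 1.8].

**(K2)** In a polarized class, every finite-energy ray of finite slope is maximal [Li].

**(K3)** In a polarized class, every maximal ray $v$ is a $\delta$-limit of rays of ample test configurations whose invariants $M^{\rm NA}$ tend to $M[v]$. This combines [BJ, Theorem C] with [T1, Corollary A].

**(K4)** A Kähler class contains a cscK metric if there is $c>0$ such that $\mathrm{DF}\ge cJ^{\rm NA}$ for all Kähler test configurations [T2, Theorem A]. Here $J^{\rm NA}$ is the slope of Aubin's functional $J$ along $u^{\mathcal X}$ [SD]. Moreover $J\le C\,d_1(0,\cdot)+C$ on $\{E=0\}$ [DR, Proposition 5.5].

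**(K5)** The weak ray of an ample test configuration stays within bounded sup distance of $u^{\mathcal X}$ [BJ]. Its velocity is distributed according to the Duistermaat–Heckman measure $\mathrm{DH}$ [H1]. In a K-unstable polarized class, $\inf\|S-\bar S\|_{L^2}$ is the supremum, over ample test configurations, of $-M^{\rm NA}$ divided by the standard deviation of $\mathrm{DH}$ [H2, Theorem 1.1].

The next lemma also follows from the Burns-type curvature estimate in [Be]. We include a short proof.

**Lemma 7.1.** *Every smooth ray has finite slope.*

*Proof.* Extend the ray to complex time $\tau$, with $t=\operatorname{Re}\tau>0$. The Monge–Ampère foliation gives diffeomorphisms $F_\tau$ of $X$, holomorphic in $\tau$, with $F_\tau^*\omega_{u_t}=\omega_{u_0}$.

Fix $x\in X$, and let $J_\tau$ be the complex structure on $T_xX$ pulled back by $F_\tau$. It is compatible with $\omega_{u_0}$, and its $(1,0)$-forms $d(z_a\circ F_\tau)$ depend holomorphically on $\tau$. So $J_\tau$ is a holomorphic map from the half-plane to the Siegel domain. The Schwarz lemma gives $|\partial_tJ_t|\le C_n/t$ in the invariant metric.

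By Mabuchi's second variation formula, $\frac{d^2}{dt^2}M(u_t)$ is a constant multiple of $\int|\bar\partial\nabla^{1,0}\dot u_t|^2\omega_{u_t}^n$, hence of $\int|\partial_tJ_t|^2\omega_{u_0}^n$. It is therefore $O(t^{-2})$, which is integrable at infinity. ∎

**Proof of Theorem C.** Smooth rays are maximal by Lemma 7.1 and (K2). For the converse, apply Theorem A with $\varepsilon=1/j$ to the $j$-th test configuration given by (K3). ∎

**Proof of Theorem B.**

(1) Necessity follows from (K1). For sufficiency, note that $\|\cdot\|_G$ is $2$-Lipschitz for $\delta$, because $E$ is $1$-Lipschitz for $d_1$.

In the polarized case, Theorem C and (K2) extend the inequality from smooth rays to all rays of finite slope. It is trivial for rays of infinite slope. So (K1) gives a cscK metric.

If $G$ is trivial, Theorem A and (K4) give
$$\mathrm{DF}\ge M^{\rm NA}\ge c\|u^{\mathcal X}\|_G\ge c'J^{\rm NA}$$
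for every Kähler test configuration. By (K4), a cscK metric exists.

(2) Theorem A gives a smooth ray with $M[u]<0$. By convexity, $\frac d{dt}M(u_t)\le M[u]$ for all $t$.

(3) The inequality $\ge$ follows from Chen's estimate [Ch]
$$M(u_t)\ge M(\phi)-\|S(\omega_\phi)-\bar S\|_{L^2}\,d_2(\phi,u_t).$$
For the reverse inequality, let $u$ be given by Theorem A for an ample test configuration. For $a\in\mathbb R$ we have $\|\dot u_0-a\|_{L^p}=\lim d_p(0,u_t-at)/t$, and the same formula holds for the weak ray. Hence (K5) gives
$$\Big|\,\|\dot u_0-a\|_{L^p}-\Big(\int|\lambda-a|^p\,d\mathrm{DH}(\lambda)\Big)^{1/p}\Big|\le\varepsilon.\tag{7.1}$$
Take $p=2$, let $a$ be the mean of $\mathrm{DH}$, and use the smooth rays $u_t-at$. Letting $\varepsilon\to0$ and applying (K5) finishes the proof. ∎

Finally, we show that the approximation in Theorem A is unavoidable.

**Proposition 7.2.** *On every polarized manifold there is an ample test configuration such that no smooth ray satisfies $\sup_X|u_t-u_t^{\mathcal X}|=o(t)$.*

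*Proof.* Take the deformation to the normal cone of a point, with small rational parameter $a>0$. Then
$$\mathrm{DH}=(1-a^n/V)\,\delta_0+nV^{-1}(\lambda+a)^{n-1}\mathbf 1_{[-a,0]}\,d\lambda .$$
Suppose such a ray exists. Then (7.1) holds with $\varepsilon=0$ for all $p$ and all shifts, so $H=\dot u_0$ has distribution $\mathrm{DH}$.

Since $H\le0$ is smooth, $|\nabla H|^2\le C|H|$. So $f=\sqrt{-H}$ is Lipschitz. Both $\{f=0\}$ and $\{f>0\}$ have positive volume. The $L^1$ Poincaré inequality applied to $\min(f,r)$ therefore gives $\mathrm{vol}\{0<f<r\}\ge cr$ for small $r$. But the formula for $\mathrm{DH}$ shows that this volume is $O(r^2)$, a contradiction. ∎
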